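\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem*{theo}{Theorem}
\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Physical measures for almost every attractor]{Physical Measures for Almost
Every Partially Hyperbolic Attractor with One-Dimensional Centers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider partially hyperbolic attractors whose central bundle is a line, or a
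dominated sum of lines. We prove that almost every $C^\infty$-small perturbation of
such an attractor has finitely many physical measures, whose basins cover Lebesgue
almost every point that it attracts. Thus Palis' conjecture on the density of systems
with finitely many physical measures holds in this class, in every dimension and every
$C^r$ topology. We assume no transversality, no regularity of the stable foliation, no
dynamical coherence and no condition on the central Lyapunov exponents.
\end{abstract}

\maketitle

\section{Introduction}

By the work of Sinai, Ruelle and Bowen, finitely many physical measures describe almost
every orbit near a hyperbolic attractor. Palis \cite{Pa} conjectured that the same
picture holds for a dense set of dynamical systems. Even among partially hyperbolic
systems one has to perturb: the product of an Anosov map with the identity of the circle
has no physical measure.

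Tsujii \cite{Ts} settled the question for partially hyperbolic endomorphisms of
surfaces. Bortolotti \cite{Bo} began to carry this over to diffeomorphisms. He proved
finiteness and full measure of the basins for three-dimensional attractors under four
hypotheses: dynamical coherence, transversality of the stable projections of unstable
leaves, an almost neutral center, and a Lipschitz stable foliation. In general the stable
foliation is only H\"older, and he left the case of a typical attractor open.

The obstacle is a vanishing central exponent. When such exponents are excluded, the
problem is well understood \cite{BV,ABV,HYY,CYZ}, most recently through the work of Cao
and Mi \cite{CM}. For u-Gibbs states with positive central exponent there are also
rigidity theorems \cite{Ka,EPZ}. Zero exponents have been treated in special families.
Viana and Yang \cite{VY} and Crovisier and Poletti \cite{CP} deal with skew-products and
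discretized Anosov flows whose center-stable foliation is absolutely continuous. Tsujii
and Zhang \cite{TZ} deal with a whole neighborhood of the time-one map of a generic
volume-preserving Anosov flow in dimension three. To our knowledge, density was open even
for attractors on 3-manifolds.

Our main result is the following.

\begin{theo}
Let $f$ be a $C^r$ diffeomorphism, $1<r\le\infty$, with an attractor carrying a dominated
splitting $E^{uu}\oplus E^c_1\oplus\dots\oplus E^c_q\oplus E^{ss}$ with $\dim E^c_i=1$.
There is a random $C^\infty$ diffeomorphism $h$, as close to the identity as we wish,
such that almost surely the attractor of $h\circ f$ has finitely many physical measures,
and their basins cover Lebesgue almost all of its basin of attraction.
\end{theo}

So the conclusion of \cite{Bo} holds for almost every attractor, without any of the four
hypotheses, in any dimension and with any number of central directions. For a center of
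arbitrary dimension, we show that almost surely every ergodic u-Gibbs state with
non-positive central exponents is physical. Precise statements are in Section 2.

The good set is dense and has full probability. We do not prove that it contains an open
and dense set, and we prove that it is residual only when the unstable foliation is
robustly minimal. Also, an almost sure statement does not decide about one given map,
as the criterion of \cite{Bo} does.

\subsection{Strategy of the proof}
We add independent noise at every scale $\delta=e^{-k}$. The noise at this scale is made
of bumps of height $\delta$ and width $e^{-\sqrt k}$. Take two expanding disks at
distance slightly below $\delta$, iterate them $Lk$ times, and keep the orbits along which
the remaining directions are not expanded. Our Main Inequality says that the two resulting
measures almost agree at a scale $\delta^{1+c}$, finer than the initial distance.

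The reason is that, in this range, the end of an orbit depends almost linearly on the
noise. Moreover, except for an exponentially small set of pairs, one orbit of a pair meets
a bump that the other avoids. A second moment estimate for a Fourier transform then fails
with probability at most a large power of $\delta$, so it holds for all disks at once.
Iterating over the scales, we find that the proportion of a disk lying in a given basin is
lower semicontinuous in the disk. This property replaces the absolute continuity of Pesin
stable manifolds. No stable holonomy is used.

Several ingredients are borrowed. Probability measures on perturbations come from
\cite{HSY,Ts}. Second moments of random Fourier transforms are a classical tool
\cite{Kah,PS}, and random roof functions were studied in \cite{Go}. The iteration over
scales is modeled on the asymptotic strong Feller property \cite{HM}. Lemmas
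\ref{pliss} and \ref{disk} are variants of the hyperbolic times of \cite{ABV}, and the
choice of the splitting in Section 5.2 also appears in \cite{CM}.

\subsection{Structure of the Work}
Section 2 defines the perturbation and states the results. Section 3 introduces the disks
and the weights that select the useful orbits. Section 4 proves the Main Inequality, and
Section 5 derives the theorems from it.

\section{Definitions and Statements}

\subsection{Prerequisites}
Let $M$ be a closed manifold, smoothly embedded in $\R^D$, $D\ge2$. We write $m$ for its
volume, $|x-y|$ for the Euclidean distance, $\Pi$ for the nearest-point projection from a
neighborhood of $M$ onto $M$, and $[x]$ for the Dirac mass at $x$.

The \textbf{basin} $B(\nu)$ of an invariant probability $\nu$ of a diffeomorphism $g$ is
the set of $x$ such that $\frac1N\sum_{t<N}[g^tx]\to\nu$. The measure is
\textbf{physical} if $m(B(\nu))>0$.

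Let $U$ be open with $f(\overline U)\subset U$; the case $U=M$ is allowed. For $g$ near
$f$, the \textbf{attractor} is $\Lambda_g=\bigcap_{t\ge0}g^t(U)$, and its basin is
$B(\Lambda_g)=\bigcup_{t\ge0}g^{-t}(U)$. No transitivity is required. An invariant
splitting $E\oplus F$ over $\Lambda_f$ is \textbf{dominated} if
$\|Df^t|_F\|\,\|(Df^t|_E)^{-1}\|\to0$ uniformly. Such splittings persist under $C^1$
perturbations, and we use the same letters for their continuations.

\begin{defi}
The attractor is \textbf{partially hyperbolic with one-dimensional centers} if it has a
splitting $E^{uu}\oplus E^c_1\oplus\dots\oplus E^c_q\oplus E^{ss}$ in which each bundle
dominates the next, $E^{uu}\neq0$ is uniformly expanded, $E^{ss}$ is uniformly contracted
(and may be zero), and each $E^c_i$ is a line.
\end{defi}

\begin{defi}
The map $g$ has \textbf{property (P)} if there are finitely many ergodic physical measures
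on $\Lambda_g$ whose basins cover $m$-almost all of $B(\Lambda_g)$.
\end{defi}

An invariant measure is \textbf{SRB} if it has positive exponents and absolutely
continuous conditional measures on Pesin unstable manifolds. It is a \textbf{u-Gibbs
state} if it has absolutely continuous conditional measures on the leaves tangent to
$E^{uu}$.

\subsection{The Random Perturbation}
Fix a $C^\infty$ function $\psi:\R^D\to[0,1]$, equal to $1$ on the unit ball and supported
in the ball of radius $2$. Fix also a $C^\infty$ probability density $\kappa$ supported in
the unit ball. For each $k\ge1$ let $A_k$ be a maximal $e^{-\sqrt k}$-separated subset of
$M$. Take independent vectors $\theta_{k,a}\in\R^D$, $a\in A_k$, with density $\kappa$,
and put
\[
X_k(x)=e^{-k}\sum_{a\in A_k}\psi\big(e^{\sqrt k}(x-a)\big)\,\theta_{k,a},
\qquad h=\Pi\circ\Big(\mathrm{id}+\sum_{k\ge J}X_k\Big).
\]
The bumps have bounded overlap, so $\|X_k\|_{C^p}\le C_pe^{-k+p\sqrt k}$ for every $p$.
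Hence $h$ is a $C^\infty$ diffeomorphism for large $J$, and $h\to\mathrm{id}$ in
$C^\infty$ as $J\to\infty$, uniformly in the $\theta_{k,a}$.

\subsection{Main Results}

\begin{teoA}
Let $f$ be a $C^r$ diffeomorphism, $1<r\le\infty$, whose attractor is partially hyperbolic
with one-dimensional centers. For every large $J$, the map $h\circ f$ has property (P)
almost surely.

In particular, for $1\le r\le\infty$, property (P) is $C^r$-dense among the
diffeomorphisms with such an attractor.
\end{teoA}

The second assertion follows by letting $J\to\infty$, after first approximating $f$ by a
smooth map if $r=1$. The next result allows any dominated splitting.

\begin{teoB}
Let $f$ be a $C^r$ diffeomorphism, $1<r\le\infty$, with a dominated splitting $E\oplus F$
on its attractor. For every large $J$, almost surely $g=h\circ f$ has the following
property: every ergodic SRB measure on $\Lambda_g$ whose exponents are positive along $E$
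and non-positive along $F$ is physical.
\end{teoB}

For $E=E^{uu}$ these measures are the ergodic u-Gibbs states with non-positive central
exponents.

\begin{corC}
Let $2\le r\le\infty$, and let $\cU$ be an open set of $C^r$ diffeomorphisms with a
partially hyperbolic splitting $TM=E^{uu}\oplus E^c\oplus E^{ss}$, $\dim E^c=1$, and
minimal strong unstable foliation. Then (P) holds on a residual subset of $\cU$.
\end{corC}

\section{Toolbox}

Until the end of Section 5.1, $f$ is $C^{1+\alpha}$ with $0<\alpha<1$, and $E\oplus F$ is a
dominated splitting on $\Lambda_f$ with $u=\dim E\ge1$. If $F=0$, the conditions on $F$
are void. We call an ergodic measure on $\Lambda_g$ \textbf{adapted} if its exponents are
positive along $E$ and non-positive along $F$. When the map is understood, $x_t$ denotes
the $t$-th iterate of $x$.

\subsection{The Cones}
Replacing $U$ by a forward iterate does not change the attractors or basins of maps near
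$f$. So we may use the standard cone construction on $\overline U$ (see
\cite[Section 2]{ABV}). It gives closed cone fields $\cC'\subset\inter\cC$ around $E$, a
closed cone field $\cC^F$ around $F$ with $\cC\cap\cC^F=0$, a smooth approximation
$\tilde F\subset\inter\cC^F$ of $F$, and a compact set $U'\subset U$. For every $g$ that
is $C^1$-close to $f$ and every $x\in\overline U$,
\[
g(x)\in\inter U',\qquad Dg\,\cC(x)\subset\inter\cC'(gx),\qquad
Dg^{-1}\cC^F(gx)\subset\cC^F(x),
\]
and $Dg$ contracts the set of $u$-planes in $\cC$, in a suitable metric. We take $J$ so
large that this holds for all the maps $h\circ f$. From now on $g,g'$ denote such maps.
They are uniformly bounded in $C^{1+\alpha}$.

We use two consequences. First, let $x_t,x'_t$ be orbits of $g,g'$, and let $E_t,E_t'$ be
the iterates along them of two $u$-planes in $\cC$. Then, for some $\lambda<1$,
\begin{equation}\label{planes}
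d(E_t,E_t')\le C\lambda^td(E_0,E_0')
+C\sum_{i\le t}\lambda^{t-i}\big(|x_i-x_i'|^\alpha+\|g-g'\|_{C^1}\big).
\end{equation}
Second, if $x,x'$ are close and the \emph{chord} $\exp_x^{-1}x'$ lies in $\cC$, then so
does the chord from $gx$ to $gx'$.

For $x\in\overline U$ put
\[
a_i(x)=\sup_{Dg^iv\in\cC^F}\frac{|Dg^iv|}{|v|},\qquad
b_i(x)=\sup_{v\in\cC}\frac{|v|}{|Dg^iv|},
\]
where $v$ ranges over the nonzero vectors of $T_xM$. These functions are continuous in
$(x,g)$ and submultiplicative. On $\Lambda_g$ they are comparable to $\|Dg^i|_F\|$ and
$\|(Dg^i|_E)^{-1}\|$. Hence, for any invariant measure, $\frac1i\log a_i$ and
$\frac1i\log b_i$ converge boundedly almost everywhere to $\lambda_F^+$ and
$-\lambda_E^-$. Here $\lambda_F^+$ is the largest exponent along $F$ and $\lambda^-_E$ is
the smallest along $E$.

An \textbf{$E$-gauge} for $g$ is a Lipschitz function $\phi$ on $M$ such that
$\phi>\frac1\ell\log b_\ell$ on $\overline U$ for some $\ell$. An \textbf{$F$-gauge} is
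defined in the same way with $a_\ell$. Given an $E$-gauge, there are $C,\varepsilon>0$
such that the following holds for all maps near $g$. If two orbits stay
$\varepsilon$-close up to time $i$, then
\begin{equation}\label{gauge}
b_i(x_0')\le C\exp\sum_{t<i}\phi(x_t).
\end{equation}
If moreover the chord from $x_0$ to $x_0'$ lies in $\cC$, then
\begin{equation}\label{chord}
|x_0-x_0'|\le C\,|x_i-x_i'|\exp\sum_{t<i}\phi(x_t).
\end{equation}
Indeed, the strict inequality in the definition gives these bounds over one block of
length $\ell$, with the factor $e^{\ell\phi(x_t)}$. One multiplies over consecutive blocks
and takes the geometric mean over the $\ell$ possible starting times. Likewise
\eqref{gauge} holds for $a_i$ with an $F$-gauge.

\subsection{The Disks}
An \textbf{admissible disk} is a $C^{1+\alpha}$ embedding $\gamma:B\to U'$ tangent to
$\cC'$, where $B=B(R)\subset\R^u$ is a closed ball centered at $0$. We write $dz$ for the
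\emph{normalized} Lebesgue measure on $B$, and $m_\gamma=\gamma_*dz$. A family of
admissible disks is \textbf{bounded} if they have a common domain and bounded
$C^{1+\alpha}$ norms and bi-Lipschitz constants.

Given an $E$-gauge $\phi$, $\chi>0$ and $H\ge1$, we say that $t$ is an
\textbf{$H$-hyperbolic time} for $x$ if
\[
\sum_{t-i\le j<t}\phi(x_j)\le\log H-\chi i\qquad\text{for all }0\le i\le t.
\]

\begin{lemma}\label{pliss}
Let $\mu$ be an invariant probability on $\Lambda_g$ with $\lambda_E^->0$ almost
everywhere, and let $\eta>0$. There are an $E$-gauge $\phi$, a number $\chi>0$ and a
continuous $\Psi\ge0$ with $\int\Psi\,d\mu<\eta$, such that for all $x\in U$ and $N\ge1$,
at most $\sum_{t<N}\Psi(x_t)$ of the times $1,\dots,N$ fail to be $1$-hyperbolic.
\end{lemma}

\begin{proof}
Take $\phi$ with $0<\phi-\frac1\ell\log b_\ell<\frac1\ell$, and put
$\Psi=(2+\phi/\chi)^+$. As $\ell\to\infty$, $\int\Psi\,d\mu$ tends to
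$\int(2-\lambda_E^-/\chi)^+d\mu$, which is less than $\eta$ for small $\chi$. If $t$ is
not hyperbolic, the average of $\Psi$ exceeds $1$ on some interval $[t-i,t)$. Choosing
such intervals greedily from the right, we get disjoint ones whose shifts $(t-i,t]$ cover
all the non-hyperbolic times.
\end{proof}

\begin{lemma}\label{disk}
Fix $g,\phi,\chi$ and a bounded family. There is $C$ with the following property. Let
$\gamma:B\to U'$ be in the family, $t\ge0$, $H\ge1$ and $HR\le1/C$. Let $Z$ be the set of
$z$ at distance at least $CHRe^{-\chi t}$ from $\partial B$ such that $t$ is
$H$-hyperbolic for $\gamma(z)$. Then there are admissible disks
$\gamma_z:B(R)\to g^t\gamma(B)$, depending measurably on $z\in Z$, with
$\gamma_z(0)=g^t\gamma(z)$ and such that:
\begin{enumerate}
\item[(a)] $D\gamma_z(0)$ is an isometry, and
$\|D\gamma_z(y)-D\gamma_z(y')\|\le C(H|y-y'|)^\alpha$;
\item[(b)] $|g^{-i}\gamma_z(y)-g^{-i}\gamma_z(y')|\le CHe^{-\chi i}|y-y'|$ for
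$0\le i\le t$;
\item[(c)] the Jacobian of $g^t\gamma$ varies by a factor at most $1+C(HR)^\alpha$ on the
preimage of $\gamma_z$;
\item[(d)] if $m_{\gamma_z}=(g^t\gamma)_*\big(p(z,z')\,dz'\big)$, then
$\int_Zp(z,z')\,dz\le1+C(HR)^\alpha$ for all $z'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x=\gamma(z)$. By \eqref{gauge}, along any orbit that is $\varepsilon$-close to that
of $x$ up to time $t$, the map $Dg^{-i}$ multiplies lengths tangent to $g^t\gamma$ by at
most $CHe^{-\chi i}$. So a path of length $10R$ in $g^t\gamma$ starting at $x_t$ has
preimages of length at most $CHRe^{-\chi i}<\varepsilon$. It can therefore neither leave
the set of such orbits nor reach the boundary.

Take two points at intrinsic distance $d$ in the intrinsic ball of radius $3R$ around
$x_t$. Their $i$-th preimages are $CHe^{-\chi i}d$-close. By \eqref{planes}, the tangent
planes there are $C(He^{-\chi i}d)^\alpha$-close. Summing over $i$ gives the distortion
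bound (c) on the whole ball. The case $i=0$ shows that the ball is a graph over its
tangent plane at $x_t$, with slope $O(\epsilon)$, where $\epsilon=(HR)^\alpha$. Let
$\gamma_z$ be this graph over the ball of radius $R$, in orthonormal coordinates. Then (a)
and (b) hold.

Let $\Jac$ be the Jacobian of $g^t\gamma$ with respect to $dz$. Where it is nonzero,
$p(z,z')=(1+O(\epsilon))\Jac(z')/\vol B(R)$. For fixed $z'$, the points $z\in Z$ with
$p(z,z')>0$ are sent into the intrinsic ball of radius $(1+O(\epsilon))R$ around
$g^t\gamma(z')$. So their measure is at most $(1+O(\epsilon))\vol B(R)/\Jac(z')$. This
gives (d).
\end{proof}

\begin{lemma}\label{return}
Let $\nu$ be adapted and $\gamma$ admissible. For $m_\gamma$-almost every $x\in B(\nu)$,
the number of $t<N$ such that $|x_t-x_{t'}|\le N^{-4}$ for some other $t'<N$ is $o(N)$.
\end{lemma}

\begin{proof}
Given $\eta>0$, apply Lemma \ref{pliss} to $\nu$. For $x\in B(\nu)$ the $1$-hyperbolic
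times have lower density at least $1-\eta$. Use Lemma \ref{disk} with $H=1$ and a small
fixed $R$. By (a) and (b), there is $i_0$ such that for $i_0\le i\le t$ the map
$y\mapsto\gamma_z(y)-g^{-i}\gamma_z(y)$ multiplies distances by at least $1/4$. So its
norm is at most $t^{-3}$ only on a set of measure $O(t^{-3})$.

Take a maximal $R/2$-separated subset of $g^t\gamma(Z)$ for the intrinsic distance. The
corresponding disks $\gamma_z$ cover $g^t\gamma(Z)$, and the concentric balls of radius
$R/4$ are disjoint. By (c), the set of $z\in Z$ such that $|x_t-x_{t-i}|\le t^{-3}$ for
some $i\in[i_0,t]$ has measure $O(t^{-2})$. For $1\le i<i_0$ we have
$|x_t-x_{t-ii_0}|\le C|x_t-x_{t-i}|$.

By Borel--Cantelli, for almost every $x$ and every large hyperbolic time $t$, the point
$x_t$ is $ct^{-3}$-far from all earlier iterates. In particular, these points with $t<N$
are $cN^{-3}$-separated. Each of the remaining iterates, of which there are at most
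$\eta N+o(N)$, is $N^{-4}$-close to at most one of them. So the number in the statement is
at most $2\eta N+o(N)$.
\end{proof}

\subsection{The Weights}
Fix an integer $L\ge1$ and let $\beta=\alpha/20$. To each large $k$ we attach the numbers
\begin{gather*}
\delta=e^{-k},\qquad s=e^{-\sqrt k},\qquad n=Lk,\qquad K=e^{\beta k},\\
\rho=K^2\delta,\qquad \sigma=K^{-2}\delta,\qquad \omega=K^{-7}.
\end{gather*}
Note that $\delta^\alpha=K^{-20}$, and that $n$ and $1/s$ are eventually smaller than any
positive power of $K$. Constants $C,c$ never depend on $k$. A \textbf{$k$-disk} is an
admissible disk $\gamma$ on $B(\rho)$ such that $D\gamma(0)$ is an isometry and
$\|D\gamma(y)-D\gamma(0)\|\le\omega$ for all $y$.

Let $\|\cdot\|_*$ be the norm on measures dual to the functions with $|\varphi|\le1$ and
$\Lip\varphi\le1$. Fix a dense sequence $\nu_1,\nu_2,\dots$ of probabilities on $M$. For
$(x_0,\dots,x_{n-1})\in M^n$ put $d_t=\min_{t'\ne t}|x_t-x_{t'}|$, and define
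\[
\Delta_\nu=\frac1n\max_{t\le n}\Big\|\sum_{j<t}[x_j]-t\nu\Big\|_*
+\frac1n\sum_{t<n}\Big(2-\frac{d_t}{\sqrt s}\Big)^+ .
\]
The \textbf{weights} at scale $k$ are the $k^2$ functions
\[
w=\min\{1,(2-N\Delta_{\nu_i})^+\},\qquad 1\le i,N\le k.
\]
For large $k$ they are $K$-Lipschitz for the maximum metric on $M^n$. We write
$w^g(x)=w(x,gx,\dots,g^{n-1}x)$ for $x\in U$, and $w^g=0$ outside $U$.

A time $t<n$ is \textbf{isolated} if $d_t>\sqrt s$. It is \textbf{private against} a point
$x'$ if, in addition, $|x_t-x'_{t'}|>\sqrt s$ for all $t'<n$.

Freeze all the $X_j$ with $j\neq k$, and write $g_\theta$ for $h\circ f$ as a function of
$\theta=(\theta_{k,a})_{a\in A_k}$, $|\theta_{k,a}|\le1$. Any two of these maps are
$C\delta$-close in $C^0$ and $C\delta/s$-close in $C^1$.

\begin{defi}
A weight $w$ is \textbf{suitable} if:
\begin{enumerate}
\item[(S1)] for every $\theta$ and every orbit of $g_\theta$ with $w^{g_\theta}(x)>0$, we
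have $a_i(x_t)\le K$ and $b_i(x_t)\le K$ whenever $0\le t\le t+i\le n$;
\item[(S2)] for the map $g_0$, every $k$-disk $\gamma$ and every $x'\in U$, the set of $x$
with $w^{g_0}(x)>0$ and no private time against $x'$ has $m_\gamma$-measure at most
$\delta^{8D^2}$.
\end{enumerate}
\end{defi}

Suitability depends only on the frozen $X_j$, and not on $X_k$.

\begin{lemma}\label{suitable}
Let $\nu$ be adapted for $g=h\circ f$. Let $\phi$ be an $E$-gauge with
$\int\phi\,d\nu\le-2\chi<0$, and let $L\ge(8D^2+1)/\chi$. Let $w_k$ be weights with
parameters $i(k),N(k)$ such that $\nu_{i(k)}\to\nu$ and $N(k)\to\infty$. Then $w_k$ is
suitable for all large $k$.
\end{lemma}

\begin{proof}
For large $k$ the maps $g_\theta$ are so close to $g$ that \eqref{gauge} and \eqref{chord}
apply. Where $w_k>0$ we have $\Delta_\nu=o(1)$. So only $o(n)$ times are not isolated, and
the sum of a fixed Lipschitz function over any $i$ consecutive times is $i$ times its
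$\nu$-integral plus $o(n)$. Take an $F$-gauge with integral at most $\beta/(2L)$. Then
\eqref{gauge} gives $a_i\le e^{\beta k/2+o(k)}$ and $b_i\le e^{o(k)}$, which proves (S1).

For (S2), cut $[0,n)$ into $O(nk^{-1/3})$ intervals of length at most $k^{1/3}$. We attach
a record to each point $x$ of the set in (S2). If an interval contains an isolated time
$t$, this time is not private, and we record a pair $(t,t')$ with
$|x_t-x'_{t'}|\le\sqrt s$. The other intervals have total length $o(n)$. On them we record
the itinerary of $x$ in a fixed finite partition of diameter less than $\varepsilon$. The
number of records is at most
\[
(n^2+1)^{O(nk^{-1/3})}\,C^{o(n)}=e^{o(n)}.
\]
Two points with the same record stay $\varepsilon$-close at all times $t<n$, because
$2\sqrt s\,C^{k^{1/3}}\to0$. The chords of a $k$-disk lie in $\cC$. So by \eqref{chord}
the points with a given record form a set of diameter at most $e^{-2\chi n+o(n)}$. The
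total measure is therefore at most
$e^{-2\chi n+o(n)}/\rho\le e^{-\chi n}/\delta\le\delta^{8D^2}$.
\end{proof}

\section{The Main Inequality}

\begin{prop}[Main Inequality]\label{main}
Almost surely, $g=h\circ f$ satisfies the following for every $L$ and all large $k$. Let
$w$ be a suitable weight, let $\varphi:M\to[0,1]$ have $\Lip\varphi\le K^3/\delta$, and
put $\Phi=w^g\cdot\varphi\circ g^n$. Then, for every $k$-disk $\gamma$ and every
$v\in\R^D$ with $|v|\le\sigma$,
\[
\Big|\int\Phi\big(\Pi(\gamma(z)+v)\big)\,dz-\int\Phi(\gamma(z))\,dz\Big|\le CK^{-1/2}.
\]
\end{prop}

The gain is that $\varphi$ may oscillate at the scale $\delta/K^3$, which is smaller than
the translation $\sigma=\delta/K^2$. We extend $\varphi$ to a function $\R^D\to[0,1]$ with
the same Lipschitz bound, supported in a fixed ball. Throughout this section $k$ is large,
the $X_j$ with $j\ne k$ are frozen, and $w$ is suitable.

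\subsection{Linearizing along Orbits}
Let $g,g'$ be two of the maps $g_\theta$. Let $\gamma,\gamma':B(\rho)\to M$ be $C^1$ maps
that are $O(\delta)$-close to a common $k$-disk, with derivatives $O(\omega)$-close to its
derivative. They are then embeddings into $U$, with tangent planes and chords in $\cC$.

For $z$ with $w^g(\gamma z)>0$, put $x_t=g^t\gamma(z)$ and
\[
E_t=Dg^t\big(\operatorname{Im}D\gamma(z)\big)\subset\cC,\qquad
F_t=Dg^{t-n}\tilde F(x_n)\subset\cC^F .
\]
Let $P_t$ be the projection onto $F_t$ along $E_t$, and let $Q_t=Dg^{n-t}P_t$. The $P_t$
are uniformly bounded. By (S1), forward iterates on $F_t$ and backward iterates on $E_t$,
between times $0$ and $n$, have norm at most $K$. Finally put
\[
e_0=\exp_{x_0}^{-1}\gamma'(z),\qquad e_{t+1}=\exp_{x_{t+1}}^{-1}g'(x_t).
\]
All the $e_t$ are $O(\delta)$.

\begin{lemma}\label{linear}
For every $\varphi:\R^D\to[0,1]$ with $\Lip\varphi\le K^3/\delta$, the integrals
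\[
I'(\varphi)=\int w^{g'}(\gamma'z)\,\varphi(g'^n\gamma'z)\,dz,\qquad
I(\varphi)=\int w^g(\gamma z)\,\varphi\Big(x_n+\sum_{t=0}^nQ_te_t\Big)dz
\]
differ by at most $CK^{-1/2}$.
\end{lemma}

\begin{proof}
Let $Z$ be the open set where $w^g(\gamma z)>0$ and $|z|<\rho-K^{3/2}\delta$. The second
condition removes a set of measure $O(K^{-1/2})$.

\emph{Step 1: shadowing.} For $z\in Z$ we look for an orbit $x'_t=\exp_{x_t}\zeta_t$ of
$g'$ with $x_0'=\gamma'(z+y)$ and $\zeta_n\in F_n$. The equations are
\[
\zeta_0-D\gamma(z)y=e_0+\mathcal R_0(y),\qquad
\zeta_{t+1}-Dg(x_t)\zeta_t=e_{t+1}+\mathcal R_{t+1}(\zeta_t).
\]
The remainders $\mathcal R_t$ vanish at $0$. On the ball of radius $K^{3/2}\delta$ their
Lipschitz constants are $O\big(\omega+(K^{3/2}\delta)^\alpha+\delta/s\big)=O(\omega)$.
Without the remainders, the unique solution with $\zeta_n\in F_n$ is
\[
\zeta_t=\sum_{i\le t}Dg^{t-i}P_ie_i-\sum_{i>t}Dg^{t-i}(1-P_i)e_i,
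\]
with $y$ determined by the first equation. So the linear system has an inverse of norm at
most $CnK$ for the maximum norm. As $nK\omega\to0$, the contraction principle gives a
unique solution of the full system in the ball of radius $K^{3/2}\delta$. It depends
continuously on $z$ and has norm $O(nK\delta)$. Moreover
\begin{equation}\label{endpoint}
x_n'=x_n+\sum_{t=0}^nQ_te_t+O(n^2K^2\omega\delta).
\end{equation}
We set $\Gamma(z)=z+y$.

\emph{Step 2: $\Gamma$ is injective and has Jacobian $1+O(n\omega)$.} For nearby points
$x,x'$, let $G(x,x')$ be the component of $\exp_x^{-1}x'$ orthogonal to $\tilde F(x)$, read
in a local frame. Then $G(x_n,x_n')=0$. On the diagonal, $DG(\xi,\xi')$ is the component of
$\xi'-\xi$ orthogonal to $\tilde F$.

If $\Gamma(z_1)=\Gamma(z_2)$, the orbits of $\gamma(z_1)$ and $\gamma(z_2)$ stay
$O(nK\delta)$-close. So the chord between their $n$-th iterates lies in $\cC$. Both
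iterates solve $G(\cdot,x_n')=0$, so this chord also lies in $\cC^F$. Hence it is zero, and
$z_1=z_2$.

By \eqref{planes}, the tangent planes of $g^t\gamma$ at $x_t$ and of $g'^t\gamma'$ at
$x'_t$ are $O(\omega)$-close for all $t\le n$. Therefore the Jacobians of $g^n\gamma$ at
$z$ and of $g'^n\gamma'$ at $\Gamma(z)$ have ratio $1+O(n\omega)$. By the implicit function
theorem applied to $G$, the map $x_n\mapsto x_n'$ between the two image disks is $C^1$,
with Jacobian $1+O(\omega)$. The claim follows by the chain rule.

\emph{Step 3: change of variables.} The weights of the two orbits differ by
$O(nK^2\delta)$. The error in \eqref{endpoint} changes $\varphi$ by
$O(n^2K^5\omega)=O(K^{-1})$. Restricting $I'$ to $\Gamma(Z)$, we obtain
\[
I'(\varphi)\ge I(\varphi)-CK^{-1/2}.
\]
The hypotheses are symmetric in $(g,\gamma)$ and $(g',\gamma')$. Exchanging them and taking
$\varphi=1$ gives $I(1)\ge I'(1)-CK^{-1/2}$. Combining this with the displayed inequality
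for $1-\varphi$ gives the upper bound for $I'(\varphi)$.
\end{proof}

\subsection{An Inequality using the Randomness}
Fix a $k$-disk $\gamma$ and a vector $|v|\le\sigma$. We use the notation above with
$g=g_0$, so that $x_t$ and $Q_t$ do not depend on $\theta$. Let $v^\top$ be the orthogonal
projection of $v$ on $T_{x_0}M$, and put
\[
Y_\theta(z)=x_n+\sum_{t<n}Q_{t+1}\big(\partial_\theta g_\theta(x_t)|_{\theta=0}
\cdot\theta\big),\qquad V(z)=Q_0v^\top .
\]

\begin{lemma}\label{fourier}
Outside a set of $\theta$ of probability at most $C\delta^{8D^2-2D-2}$, every $\varphi$ as
in Proposition \ref{main} satisfies
\[
\Big|\int w^g(\gamma z)\big[\varphi(Y_\theta+V)-\varphi(Y_\theta)\big]\,dz\Big|
\le CK^{-1/2}.
\]
\end{lemma}

\begin{proof}
Fix a real Schwartz function $\vartheta$ on $\R$ with $\hat\vartheta=1$ on $[-1,1]$, and
let $\vartheta_K(\tau)=K^{-1/2}\vartheta(K^{-1/2}\tau)$. On the real line write
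\[
[1]-[0]=\mathfrak l_1+\mathfrak l_2,\qquad \mathfrak l_1=([1]-[0])*\vartheta_K .
\]
The total variation of $\mathfrak l_1$ is $O(K^{-1/2})$. That of $\mathfrak l_2$ is
bounded, and $\hat{\mathfrak l}_2=0$ on $[-K^{-1/2},K^{-1/2}]$. So, up to $O(K^{-1/2})$,
the integral in the statement equals $\int\varphi\,d\mathfrak m_\theta$. Here
$\mathfrak m_\theta$ is the image of $w^g(\gamma z)\,dz\otimes\mathfrak l_2$ under
$(z,\tau)\mapsto Y_\theta(z)+\tau V(z)$. Its Fourier transform is
\[
\hat{\mathfrak m}_\theta(\xi)=\int w^g(\gamma z)\,
\hat{\mathfrak l}_2(\xi\cdot V(z))\,e^{-i\xi\cdot Y_\theta(z)}\,dz .
\]
Let $Z_\xi$ be the set where $w^g(\gamma z)>0$ and $|\xi\cdot V(z)|>K^{-1/2}$. Then
\begin{equation}\label{second}
\E|\hat{\mathfrak m}_\theta(\xi)|^2\le C\iint_{Z_\xi\times Z_\xi}
\big|\E\,e^{i\xi\cdot(Y_\theta(z)-Y_\theta(z'))}\big|\,dz\,dz'.
\end{equation}
By (S2), the pairs for which $\gamma(z)$ has no private time against $\gamma(z')$
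contribute at most $C\delta^{8D^2}$.

Consider a pair with a private time $t$, and choose $a\in A_k$ with $|f(x_t)-a|\le s$. We
have
\[
\partial_{\theta_{k,a}}g_\theta(x)|_{\theta=0}
=\delta\,\psi\big((f(x)-a)/s\big)\,D\Pi .
\]
Here $D\Pi$ is taken at a point close to $M$, so it maps $\R^D$ onto $T_{gx}M$ with a
uniformly bounded right inverse. The bump equals $1$ at $x=x_t$. Since $f$ is bi-Lipschitz
and $\sqrt s\gg s$, it vanishes at every other time $t'<n$ of this orbit, and at all times
$t'<n$ of the orbit of $\gamma(z')$. So the coefficient of $\theta_{k,a}$ in the phase
$\xi\cdot(Y_\theta(z)-Y_\theta(z'))$ is the linear form
$\delta\,\xi\circ Q_{t+1}\circ D\Pi$. On the other hand,
\[
V(z)=Q_{t+1}\big(Dg^{t+1}P_0v^\top\big),\qquad
|Dg^{t+1}P_0v^\top|\le CK\sigma=C\delta/K .
\]
As $z\in Z_\xi$, this forces $\|\xi\circ Q_{t+1}\|\ge cK^{1/2}/\delta$. So the coefficient
has norm at least $cK^{1/2}$. The phase is affine in the independent vectors
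$\theta_{k,a}$. Hence the expectation in \eqref{second} is at most
$\sup_{|\eta|\ge cK^{1/2}}|\hat\kappa(\eta)|$, which is $O(\delta^{8D^2})$ because $\kappa$
is smooth with compact support.

Thus $\E|\hat{\mathfrak m}_\theta(\xi)|^2\le C\delta^{8D^2}$ for every $\xi$. Let
$\kappa'(y)=\delta^{-2D}\kappa(y/\delta^2)$. By Plancherel's theorem,
\[
\E\|\kappa'*\mathfrak m_\theta\|_{L^2}^2\le C\delta^{8D^2}\|\kappa'\|_{L^2}^2
\le C\delta^{8D^2-2D}.
\]
So $\|\kappa'*\mathfrak m_\theta\|_{L^2}\le\delta$ outside a set of the stated probability.
In that case, for every $\varphi$,
\[
\Big|\int\varphi\,d\mathfrak m_\theta\Big|
\le\|\varphi\|_{L^2}\|\kappa'*\mathfrak m_\theta\|_{L^2}+C\delta^2\Lip\varphi
\le CK^3\delta .\qedhere
\]
\end{proof}

\subsection{Proof of the Main Inequality}
Fix $L$. Among the pairs $(\gamma,v)$ formed by a $k$-disk and a vector $|v|\le\sigma$,
choose a maximal family for which the triples $(\gamma(0),D\gamma(0),v)$ are
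$\omega\rho$-separated. This family is not random. Since $\omega\rho\ge\delta^{5/4}$, it
has at most $C(\omega\rho)^{-2D-D^2}\le\delta^{-3D^2}$ elements.

Apply Lemma \ref{fourier} to each element and each suitable weight. Conditionally on the
frozen $X_j$, the probability that one of the conclusions fails is at most
$Ck^2\delta^{5D^2-2D-2}$. So the same bound holds unconditionally, and it is summable in
$k$. By Borel--Cantelli, almost surely all the conclusions hold for every $L$ and all large
$k$.

Now let $(\gamma,v)$ be arbitrary, and let $(\gamma_*,v_*)$ be an element of the family
whose triple is $\omega\rho$-close to that of $(\gamma,v)$. Then
\[
|\gamma-\gamma_*|\le4\omega\rho,\qquad \|D\gamma-D\gamma_*\|\le3\omega,\qquad
|v-v_*|\le\omega\rho .
\]
Let $\theta$ be the actual value of the noise at scale $k$. We use Lemma \ref{linear}
twice, comparing $(g_0,\gamma_*)$ first with $(g_\theta,\gamma)$ and then with
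$(g_\theta,\Pi(\gamma+v))$. In both cases
\[
e_{t+1}=\partial_\theta g_\theta(x_t)|_{\theta=0}\cdot\theta+O(\delta^2).
\]
In the first case $e_0=O(\omega\rho)$, and in the second $e_0=v_*^\top+O(\omega\rho)$.
Since $\|Q_t\|\le CK$, the point $x_n+\sum Q_te_t$ is $Y_\theta$ in the first case and
$Y_\theta+V$ in the second, up to an error
$O(K\omega\rho+nK\delta^2)=O(K^{-4}\delta)$. This error changes $\varphi$ by $O(K^{-1})$.
Lemma \ref{fourier} for $(\gamma_*,v_*)$ completes the proof. \qed

\section{Physical Measures}

From here on the arguments are deterministic. We fix $g=h\circ f$ satisfying the Main
Inequality.

\subsection{Existence of Physical Measures}

\begin{prop}\label{lsc}
Let $\nu$ be adapted. On every bounded family of admissible disks, the function
$\gamma\mapsto m_\gamma(B(\nu))$ is lower semicontinuous for uniform convergence.
\end{prop}

\begin{proof}
Fix $\gamma$ in the family and $\eta>0$. Take $\phi,\chi,L$ as in Lemma \ref{suitable}, and
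put $C_1=4/\beta$.

\emph{Step 1: choice of the weights.} By Lemma \ref{return} and the definition of the
basin, $m_\gamma$-almost every $x\in B(\nu)$ satisfies
\[
\max_{T\le C_1n}\Delta_\nu(x_T,\dots,x_{T+n-1})\to0\qquad\text{as }k\to\infty .
\]
By Egorov's theorem the convergence is uniform on a set $\mathcal G$ with
$m_\gamma(\mathcal G)\ge m_\gamma(B(\nu))-\eta$. Choose weights $w_k$ with
$\nu_{i(k)}\to\nu$, and with $N(k)\to\infty$ so slowly that, for large $k$, $w_k=1$ on all
these segments of orbits of $\mathcal G$. By Lemma \ref{suitable} they are suitable for
large $k$. Moreover $\Delta_\nu\le\epsilon_k$ where $w_k>0$, for some $\epsilon_k\to0$.

Let $k_0$ be large and $k_{j+1}=\lfloor(1+\beta/2)k_j\rfloor$. A subscript $j$ on
$n,K,\delta,\rho,\sigma$ refers to the scale $k_j$. Put $T_j=\sum_{i<j}n_i$, so that
$T_j\le C_1n_j$. Define
\[
W_j(x)=\prod_{i<j}w^g_{k_i}(x_{T_i}),\qquad W_\infty=\lim_jW_j .
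\]
Then $W_\infty=1$ on $\mathcal G$. If $W_j(x)>0$, then
\[
\max_{t\le T_j}\Big\|\sum_{i<t}[x_i]-t\nu\Big\|_*\le\sum_{i<j}\epsilon_{k_i}n_i .
\]
The right side is $o(n_j)$ as $j\to\infty$. It is also an arbitrarily small multiple of
$n_j$, for all $j$, when $k_0$ is large. Therefore $W_\infty(x)>0$ implies $x\in B(\nu)$,
and $W_j(x)>0$ implies that $T_j$ is a $K_j$-hyperbolic time for $x$.

\emph{Step 2: cutting into small disks.} Let $\gamma'$ be any disk of the family. Apply
Lemma \ref{disk} to it with $t=T_j$, $H=K_j$ and $R=\rho_j$. Since
$(HR)^\alpha\le K_j^{-17}$, the resulting disks $\gamma'_z$ are $k_j$-disks. By (b), $W_j$
varies by $O(K_j^2\rho_j)$ on the preimage of each of them. So (d) gives
\[
\int_ZW_j(\gamma'z)\,p(z,z')\,dz\le W_j(\gamma'z')+CK_j^{-1}.
\]
The integrals in $z'$ of the left side and of $W_j(\gamma'z')$ differ by $O(K_j\rho_j)$,
which is the loss near the boundary. Hence these two functions are $CK_j^{-1}$-close in
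$L^1$. In other words, the measures
\begin{equation}\label{cut}
g^{T_j}_*(W_j\,m_{\gamma'})\qquad\text{and}\qquad
\int_ZW_j(\gamma'z)\,m_{\gamma'_z}\,dz
\end{equation}
are $CK_j^{-1}$-close in total variation.

\emph{Step 3: iteration.} Fix $l\ge1$ and put $\varphi_l=1$. For $j=l-1,\dots,0$ define
\[
\Phi_j=w^g_{k_j}\cdot\varphi_{j+1}\circ g^{n_j},\qquad
\varphi_j(x)=\int\Phi_j\big(\Pi(x+\sigma_jv)\big)\,\kappa(v)\,dv .
\]
These functions take values in $[0,1]$, and $\Lip\varphi_j\le C/\sigma_j$. Since
$(1+2\beta)(1+\beta/2)<1+3\beta$, we have $\Lip\varphi_{j+1}\le K_j^3/\delta_j$. So the
Main Inequality applies to $\Phi_j$: the integrals of $\Phi_j$ and $\varphi_j$ over any
$k_j$-disk differ by at most $CK_j^{-1/2}$. By \eqref{cut},
\begin{align*}
\int W_{j+1}\cdot\varphi_{j+1}\circ g^{T_{j+1}}\,dm_{\gamma'}
&=\int W_j\cdot\Phi_j\circ g^{T_j}\,dm_{\gamma'}\\
&=\int W_j\cdot\varphi_j\circ g^{T_j}\,dm_{\gamma'}+O(K_j^{-1/2}).
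\end{align*}
Summing over $j<l$ gives
\[
\int W_l\,dm_{\gamma'}=\int\varphi_0\,dm_{\gamma'}+O(K_0^{-1/2}),
\]
with a constant independent of $l$, $k_0$ and $\gamma'$. The function $\varphi_0$ does not
depend on $\gamma'$, and it is $C/\sigma_0$-Lipschitz. Comparing $\gamma'$ with $\gamma$
and letting $l\to\infty$, we obtain
\[
m_{\gamma'}(B(\nu))\ge\int W_\infty\,dm_{\gamma'}
\ge m_\gamma(B(\nu))-\eta-CK_0^{-1/2}-\frac C{\sigma_0}\|\gamma-\gamma'\|_{C^0}.
\]
Choose $k_0$ large, and then $\gamma'$ close to $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Almost surely the Main Inequality holds for each $\alpha$ in a fixed sequence tending to
$0$. Let $\nu$ be an adapted SRB measure. Its Pesin unstable manifolds lie in $\Lambda_g$,
are tangent to $E$, and are $C^{1+\alpha}$ for small $\alpha$. So one of them contains a
small admissible disk $\gamma$ with $m_\gamma(B(\nu))>0$. In a chart, the small translates
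of $\gamma$ along a transverse subspace form a bounded family. By Proposition \ref{lsc},
the sufficiently close ones all meet $B(\nu)$ in positive measure. Fubini's theorem gives
$m(B(\nu))>0$.
\end{proof}

\subsection{Proof of Theorem A}
Almost surely, the Main Inequality holds for each of the splittings $E\oplus F$ with
$E=E^{uu}\oplus E^c_1\oplus\dots\oplus E^c_i$, $0\le i\le q$. Fix such a map $g$, and
suppose that (P) fails. We treat finiteness and the measure of the basins together.

\subsubsection{A limit measure}
The ergodic physical measures on $\Lambda_g$ form an at most countable list, possibly
empty. Basins are invariant, and $g$ preserves null sets. So for each $j$ there is a compact
set $\Sigma_j\subset g(U)$ of positive volume that is disjoint from the basins of the first
$j$ measures of the list. We may take $\operatorname{diam}\Sigma_j\to0$. After passing to a
subsequence, the $\Sigma_j$ converge to a point $x_*\in\inter U'$.

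Choose $N_j\ge j$ so large that the $1/N_j$-neighborhood $\Sigma_j'$ of $\Sigma_j$
satisfies $m(\Sigma'_j)\le(1+1/j)\,m(\Sigma_j)$. Let $m_j$ be the normalized volume on
$\Sigma_j$. After passing to a further subsequence,
\[
\mu_j=\frac1{N_j}\sum_{t=1}^{N_j}g^t_*m_j\longrightarrow\mu ,
\]
where $\mu$ is an invariant probability on $\Lambda_g$.

Let $i$ be the largest index such that the exponents along
$E=E^{uu}\oplus E^c_1\oplus\dots\oplus E^c_i$ are positive $\mu$-almost everywhere. Let $F$
be the sum of the other bundles. Either $F=E^{ss}$, or the exponent of the line
$E^c_{i+1}$ is non-positive on a set of positive measure. By domination, in both cases a
positive proportion of the ergodic components of $\mu$ are adapted. Let $\Omega$ be the set
of points whose forward and backward empirical measures converge to the same adapted
measure. Then $\mu(\Omega)=2\eta$ for some $\eta>0$. Take $\phi,\chi,\Psi$ from Lemma
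\ref{pliss} for $\mu$ and $\eta$.

\subsubsection{Limit disks}
Using parallel planes in a chart, foliate a neighborhood of $x_*$ by a bounded family of
admissible disks. Pick $x$ with law $m_j$ and, independently, $t$ uniformly in
$\{1,\dots,N_j\}$. Then $g^tx$ has law $\mu_j$. By Lemma \ref{pliss}, for large $j$ the
event that $t\ge\sqrt{N_j}$ and $t$ is $1$-hyperbolic for $x$ has probability at least
$1-\eta$.

On this event, apply Lemma \ref{disk} to the leaf through $x$, with $H=1$ and a small fixed
$R$. It gives a disk centered at $g^tx$. Let $\hat\mu_j$ be the law of this disk, a measure
of mass at least $1-\eta$. By (a), all these disks lie in one bounded family that is compact
in $C^1$.

By (b), the $t$-th preimage of the disk lies in $\Sigma_j'$ when $j$ is large. Use (d) on
each leaf and integrate over the leaves. This gives
\begin{equation}\label{dom}
\int m_\gamma\,d\hat\mu_j(\gamma)\le\frac C{N_j\,m(\Sigma_j)}
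\sum_{t=1}^{N_j}g^t_*\big(m|_{\Sigma_j'}\big)=C(\mu_j+\mu_j'),
\end{equation}
where $\mu_j'$ has mass at most $1/j$.

Pass to a subsequence with $\hat\mu_j\to\hat\mu$. The limit has three properties.
\begin{enumerate}
\item[(i)] The law of the center $\gamma(0)$ under $\hat\mu$ is at most $\mu$, and has mass
at least $1-\eta$. So $\gamma(0)\in\Omega$ on a set of positive $\hat\mu$-measure.
\item[(ii)] By \eqref{dom}, $\int m_\gamma\,d\hat\mu\le C\mu$. So for $\hat\mu$-almost
every $\gamma$, the forward and backward empirical measures of $m_\gamma$-almost every
point converge to the same limit.
\item[(iii)] By (b), every $\gamma$ in the support of $\hat\mu$ satisfies
$\operatorname{diam}g^{-t}\gamma\le Ce^{-\chi t}$ for all $t\ge0$. So all its points have
the same backward averages.
\end{enumerate}
Hence there are a disk $\gamma$ in the support of $\hat\mu$ and an adapted measure $\nu$
such that $m_\gamma(B(\nu))=1$.

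\subsubsection{Conclusion}
By Proposition \ref{lsc}, $m_{\gamma'}(B(\nu))\ge1/2$ for all $\gamma'$ in an open
neighborhood of $\gamma$ in the family. The $\hat\mu_j$-measure of this neighborhood is
bounded below for large $j$. Evaluate \eqref{dom} on the invariant set $B(\nu)$. For some
$c>0$ and all large $j$ in our subsequence,
\[
c\le C\big(m_j(B(\nu))+1/j\big).
\]
So $B(\nu)$ meets $\Sigma_j$ in positive volume for arbitrarily large $j$. Then $\nu$ is an
ergodic physical measure, and it belongs to the list. But $\Sigma_j$ avoids its basin for
all large $j$. This contradiction proves Theorem A. \qed

\subsection{Proof of Corollary C}
We use the following facts from \cite[Section 11.2]{BDV}.
\begin{itemize}
\item The u-Gibbs states form a nonempty compact set that varies upper semicontinuously
with the map, and their ergodic components are u-Gibbs states.
\item For an ergodic u-Gibbs state $\nu$, Lebesgue almost every point of $\nu$-almost every
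strong unstable leaf lies in $B(\nu)$.
\item For $m$-almost every point, every limit of the empirical measures is a u-Gibbs state.
\end{itemize}
Let $\cU_+\subset\cU$ be the set of maps whose u-Gibbs states all have positive central
exponent. This set is open and its elements satisfy (P), by \cite{ABV,AV}.

Let $g\in\cU\setminus\overline{\cU_+}$ satisfy the Main Inequality for $E=E^{uu}$. Such
maps are dense in $\cU\setminus\overline{\cU_+}$. The map $g$ has an adapted ergodic
u-Gibbs state $\nu$, and so an unstable disk $\gamma$ with $m_\gamma(B(\nu))=1$. By
minimality, every strong unstable leaf contains disks converging to $\gamma$ within a
bounded family. By Proposition \ref{lsc}, every leaf meets $B(\nu)$ in positive measure.
Hence $\nu$ is the only u-Gibbs state of $g$.

By upper semicontinuity, uniqueness of the u-Gibbs state is a $G_\delta$ condition. So it is
residual in $\cU\setminus\overline{\cU_+}$, and it implies (P) by the third fact. \qed

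\end{document}
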